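# The exact law of the spectrum of the one-dimensional white-noise Schrödinger operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the joint law of all Dirichlet eigenvalues and norming constants of $-d^2/dx^2+\text{white noise}$ on an interval. It has an explicit density, with no unknown constant, relative to a Gaussian perturbation of the free spectrum. The proof treats the spectral map as an anticipative transformation of Wiener space and evaluates its Carleman–Fredholm determinant. On the circle, we prove that the nonlinear Fourier transform of KdV preserves white noise, so that the actions of the spectral gaps are independent exponential variables. Finally, we give an explicit Gibbs description of the critical random Schrödinger point process $\mathrm{Sch}_\tau$.

## 1. Introduction

Hariya [H] proved explicit Girsanov formulas for anticipative transformations built from the group
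$$\mathbb T_z\phi=\phi-\log\Big(1+(e^z-1)\frac{\int_0^\cdot e^{2\phi}}{\int_0^1e^{2\phi}}\Big).$$
His motivation was the scarcity of examples in which the Carleman–Fredholm determinant can be computed. His formulas rest on a theorem of Matsumoto and Yor [MY]: given the orbit of a Brownian path $B$ under this group, the endpoint $B_1$ has density
$$p_t(\kappa)=\frac{e^{-t\cosh\kappa}}{2K_0(t)},\tag{1.1}$$
where $t=e^{B_1}/\int_0^1e^{2B}$ and $K_0$ is the Macdonald function.

When $\phi=\log|\psi|$ and $\psi$ is a Schrödinger eigenfunction, $\mathbb T_z$ is the classical deformation that changes one norming constant. We use all these deformations at once, together with those that move the eigenvalues. This gives coordinates on the whole of Wiener space, in which we compute the measure.

### Previous results

For the white-noise Schrödinger operator, the infinite-volume density of states is explicit [FL, Ha, FN]; see [FLD] for a recent matrix version. The law of a single eigenvalue is characterized by a Riccati diffusion. Cambronero and McKean [CM] expressed the density of the periodic ground state as a path integral, and its tails were found in [CM, CRR].

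Joint laws have been studied in limiting regimes. Dumaz and Labbé [DL] obtained Poisson and $\mathrm{Sch}_\tau$ limits in large volume. Dong, Jian and Yuan [DJY] obtained the first-order high-energy expansion on a fixed interval. The process $\mathrm{Sch}_\tau$ of Kritchevski, Valkó and Virág [KVV] is defined by coupled stochastic differential equations.

White noise is invariant under periodic KdV [QV, O]. McKean and Vaninsky [MV] studied the Gibbs measure of the cubic Schrödinger equation in action-angle variables. Exact spectral laws are known for certain finite Jacobi matrices [DE, GGKL]. Zhang and Liu [ZL] recently computed the Gaussian divergence of the deformation of one norming constant. Their identity is the infinitesimal form of Theorem 1(b) below.

To my knowledge, no formula for the joint law of the eigenvalues was known in any of the three models below.

### The interval

Let $\xi=\sigma\dot B$ be white noise on $[0,1]$, with $\sigma>0$. Intervals of other lengths reduce to this case by scaling. Write $\xi=m+q$, where $m=\sigma B_1$ is independent of $q$.

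Let $\lambda_1<\lambda_2<\cdots$ be the Dirichlet eigenvalues of $-d^2/dx^2+q$, with normalized eigenfunctions $\psi_n$. The eigenvalues for the potential $\xi$ are $m+\lambda_n$. Put
$$\eta_n=\lambda_n-\pi^2n^2,\qquad \kappa_n=\log\Big|\frac{\psi_n'(1)}{\psi_n'(0)}\Big|,\qquad a_n=\pi^2n^2\prod_{j\ne n}\frac{\pi^2j^2}{|\lambda_j-\lambda_n|},$$
$$E_n=4a_n\big(\cosh\kappa_n-(-1)^n\cos\sqrt{\lambda_n}\big).$$
The data $(\lambda_n,\kappa_n)_{n\ge1}$ determine $q$. Let $\nu$ be the law under which all the $\eta_n$ and $\kappa_n$ are independent centered Gaussians, with variances $\sigma^2/2$ and $\sigma^2/(8\pi^2n^2)$ respectively.

**Theorem 1.**

(a) *The law of $(\lambda_n,\kappa_n)_{n\ge1}$ has the following density with respect to $\nu$:*
$$\mathbf 1_{\{\lambda_1<\lambda_2<\cdots\}}\exp\Big(-\frac1{\sigma^2}\sum_{n=1}^\infty\big[E_n-\eta_n^2-4\pi^2n^2\kappa_n^2\big]\Big).\tag{1.2}$$

(b) *Given all the eigenvalues, the $\kappa_n$ are independent, and $\kappa_n$ has the Matsumoto–Yor density (1.1) with $t=4a_n/\sigma^2$.*

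(c) *With respect to $\bigotimes_n\mathcal N(\pi^2n^2,\sigma^2/2)$, the eigenvalues have joint density*
$$\mathbf 1_{\{\lambda_1<\lambda_2<\cdots\}}\prod_{n=1}^\infty\frac{4\sqrt\pi\,n}{\sigma}\,K_0\Big(\frac{4a_n}{\sigma^2}\Big)\exp\Big(\frac{\eta_n^2+4(-1)^na_n\cos\sqrt{\lambda_n}}{\sigma^2}\Big).\tag{1.3}$$

*The series and the product converge $\nu$-almost surely, the product to a positive limit.*

### The circle

Now regard $q$ as a periodic potential. It belongs to the Sobolev space $\mathcal H$ of real mean-zero elements of $H^{-1}(\mathbb R/\mathbb Z)$. Let $\Delta(\lambda)$ be half the trace of the monodromy matrix, and let $[\lambda_n^-,\lambda_n^+]$ be the $n$th spectral gap. The KdV actions are
$$I_n=\frac2\pi\int_{\lambda_n^-}^{\lambda_n^+}\operatorname{arcosh}|\Delta(\lambda)|\,d\lambda .$$
They parametrize the periodic spectrum. Let $\Psi:\mathcal H\to\mathcal H$ be the Birkhoff map, or nonlinear Fourier transform, normalized by $d_0\Psi=\mathrm{Id}$. The $n$th Fourier coefficient of $\Psi(q)$ is $\sqrt{2\pi nI_n}\,e^{-i\theta_n}$, where $\theta_n$ is the angle conjugate to $I_n$.

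**Theorem 2.** *The map $\Psi$ preserves the law of $q$. Equivalently, all the $I_n$ and $\theta_n$ are independent, $I_n$ is exponential with mean $\sigma^2/(2\pi n)$, and $\theta_n$ is uniform.*

In particular, every flow $\theta\mapsto\theta+t\,\omega(I)$ with measurable $\omega$ preserves white noise. The KdV flow is one example.

### The critical point process

Let $\mathcal B$ and $\mathcal W$ be independent real and complex Brownian motions with $\mathbb E\mathcal B_1^2=\mathbb E|\mathcal W_1|^2=1$. Following [KVV], solve
$$d\varphi^\lambda=\lambda\,dt+d\mathcal B+\operatorname{Re}(e^{-i\varphi^\lambda}d\mathcal W),\qquad\varphi^\lambda(0)=0.$$
The points $(\lambda_n)_{n\in\mathbb Z}$ of $\mathrm{Sch}_\tau$ are defined by $\varphi^{\lambda_n/\tau}(\tau)=2\pi n$. Put
$$t_n(\lambda)=\frac{8e^{-\tau/8}}{\tau}\prod_{j=1}^\infty\frac{(2\pi j)^2}{(\lambda_{n+j}-\lambda_n)(\lambda_n-\lambda_{n-j})}.\tag{1.4}$$

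**Theorem 3.** *The products (1.4) converge almost surely. For each $N$, given $(\lambda_j)_{|j|>N}$, the remaining points have a density on the simplex $\lambda_{-N-1}<\lambda_{-N}<\dots<\lambda_N<\lambda_{N+1}$ proportional to*
$$\lim_{R\to\infty}\prod_{|j|\le R}\frac{K_0(t_j(\lambda))}{K_0(t_j(\lambda^*))}.\tag{1.5}$$
*Here $\lambda^*$ is any fixed configuration in this simplex. The limit exists and is positive.*

This is an analogue of the DLR equations for $\mathrm{Sine}_\beta$ [DHLM]. We do not claim that these conditional laws determine $\mathrm{Sch}_\tau$ uniquely.

Sections 2–6 prove Theorem 1. Sections 7 and 8 prove Theorems 2 and 3. All three proofs exploit the fact that spectral coordinates are canonical, which for $(\lambda_n,\kappa_n)$ goes back to Flaschka and McLaughlin [FM].

## 2. A Girsanov formula for symplectic shifts

Let $W=\{Q\in C[0,1]:Q(0)=Q(1)=0\}$, and let $\mu$ be the law of the bridge $Q(x)=\sigma B_x-mx$. Let $H=\{h\in W:h'\in L^2\}$, with norm $\|h'\|_2$. Set
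$$e_{2n-1}=-\sqrt2\cos2\pi nx,\qquad e_{2n}=\sqrt2\sin2\pi nx,\qquad g_j(Q)=\int_0^1e_j\,dQ .$$
The map $g=(g_j)$ is injective and identifies $H$ with $\ell^2$. It sends $\mu$ to $\gamma=\mathcal N(0,\sigma^2)^{\otimes\mathbb N}$.

Let $P_N$ be the projection onto the first $2N$ coordinates. The matrix $J_{jl}=\int e_je_l'$ is block diagonal, with $J_{2n,2n-1}=-J_{2n-1,2n}=2\pi n$.

A measurable map $u:W\to H$ is called $H$-$C^1$ if, almost surely, $h\mapsto u(Q+h)$ is differentiable on $H$ and its derivative $\nabla u$ is continuous in the Hilbert–Schmidt norm.

We use the Ramer–Kusuoka formula in the form due to Üstünel and Zakai [UZ], stated here for $\sigma=1$. An $H$-$C^1$ map belongs to $\mathbb D^{1,2}_{\rm loc}(H)$. If $T=\mathrm{Id}+u$ is injective and $I+\nabla u$ is almost surely invertible, then for measurable $F\ge0$,
$$\mathbb E\Big[F\circ T\;|\det{}_2(I+\nabla u)|\,e^{-\delta u-|u|^2/2}\Big]=\mathbb E[F\mathbf 1_{T(W)}].\tag{2.1}$$
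Here $\delta$ is the Skorokhod integral and $\det_2$ is the Carleman–Fredholm determinant.

**Proposition 4.** *Let $u$ be $H$-$C^1$, with $T=\mathrm{Id}+u$ injective. Suppose that almost surely $M=I+\nabla u$ is symplectic, in the sense that $JM^\top f\in\ell^2$ and $MJM^\top f=Jf$ for all finitely supported $f$. Then almost surely*
$$|\det{}_2M|=\exp\big(-\lim_N\operatorname{tr}P_N\nabla u\big)>0.$$
*Moreover, $\Theta=\lim_N\frac12\big(|P_Ng\circ T|^2-|P_Ng|^2\big)$ exists in probability, and*
$$\mathbb E\big[F\circ T\;e^{-\Theta/\sigma^2}\big]=\mathbb E[F\mathbf 1_{T(W)}].$$

*Proof.* By scaling, take $\sigma=1$. Put $A=\nabla u$. The range of $M$ contains all finitely supported vectors and $A$ is compact, so $M$ is invertible. The operator $A'=M^{-1}-I=-M^{-1}A$ is Hilbert–Schmidt.

Let $M_N$, $M_N'$ and $J_N$ be the compressions of $M$, $M^{-1}$ and $J$ to the range of $P_N$. From $M^{-1}Jf=JM^\top f$ we get $M_N'=J_NM_N^\top J_N^{-1}$. Hence $\det M_N'=\det M_N$.

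On the other hand,
$$M_NM_N'=P_N-P_NA(I-P_N)A'P_N .$$
The last term has trace norm at most $\|A(I-P_N)\|_{HS}\|A'\|_{HS}$, which tends to $0$. Therefore $|\det M_N|\to1$. Since $\det_2M=\lim_N\det M_N\,e^{-\operatorname{tr}P_NA}\ne0$, the first assertion follows.

The operator $\delta$ is local and is continuous on $\mathbb D^{1,2}(H)$. Hence
$$\delta u=\lim_N\delta(P_Nu)=\lim_N\big(\langle P_Nu,P_Ng\rangle-\operatorname{tr}P_NA\big)$$
in probability. The two traces cancel in (2.1), leaving $e^{-\Theta}$. ∎

## 3. Deterministic spectral theory

Let $Q$ be real and continuous with $Q(0)=0$, and let $q=Q'$. The equation $-y''+qy=\lambda y$ means
$$y'=Qy+p,\qquad p'=-(Q^2+\lambda)y-Qp .$$
Let $c$ and $s$ be the solutions with $c(0)=s'(0)=1$ and $c'(0)=s(0)=0$. As elements of $C^1[0,1]$ they depend analytically on $(\lambda,Q)$. By Gronwall's inequality they have order at most $1/2$ in $\lambda$.

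Put $D(\lambda)=s(1,\lambda)$ and $\Delta(\lambda)=\frac12(c(1,\lambda)+s'(1,\lambda))$. A dot on these functions denotes $\partial_\lambda$. The eigenvalues are the zeros of $D$. They are simple and depend continuously on $Q$.

We use the following facts. The first three are in [PT, Chapters 2, 3, 5, 6] for $q\in L^2$. They extend to our setting by uniform approximation of $Q$, apart from one positivity statement that we check below.

**(F1) Norming constants.** At $\lambda=\lambda_n$,
$$s'(1)=1/c(1)=(-1)^ne^{\kappa_n},\qquad \int_0^1s^2=\dot D(\lambda_n)\,s'(1).$$

**(F2) Canonical relations.** Put $\chi_n=cs-\psi_n^2\int_0^1cs$, evaluated at $\lambda_n$. The derivatives of $\lambda_n$ and $\kappa_n$ in a direction $h\in H$ are $\int\psi_n^2h'$ and $\int\chi_nh'$. The functions $\psi_n^2$ and $\chi_n$ are $C^1$ and vanish at $0$ and $1$. They satisfy
$$\int\psi_j^2(\psi_n^2)'=\int\chi_j\chi_n'=0,\qquad\int\chi_j(\psi_n^2)'=\tfrac12\delta_{jn}.$$

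**(F3) Changing one coordinate.** Each of the following maps $Q\mapsto Q-2\omega'/\omega$ changes one of the data $(\lambda_j,\kappa_j)_{j\ge1}$ and preserves all the others.

- For $r\in\mathbb R$, the choice $\omega=1+(e^r-1)\int_0^x\psi_n^2$ replaces $\kappa_n$ by $\kappa_n-r$. It replaces $\psi_n$ by a multiple of $\psi_n/\omega$, so it is Hariya's $\mathbb T_r$ acting on $\log|\psi_n|$.
- Let $\lambda\in(\lambda_{n-1},\lambda_{n+1})\setminus\{\lambda_n\}$, where $\lambda_0=-\infty$. Let $w$ be the solution at $\lambda$ with $w(0)=1$ and $w(1)=c(1,\lambda_n)$, and put $s_n=s(\cdot,\lambda_n)$. The choice $\omega=ws_n'-w's_n$ replaces $\lambda_n$ by $\lambda$.

In both cases $\omega>0$ and $\omega'/\omega\in H$. In the second case, approximation gives only $\omega\ge0$, together with $\omega(0)=\omega(1)=1$ and $\omega'=(\lambda-\lambda_n)ws_n$. At a zero $x_0$ of $\omega$ we would have $\omega'(x_0)=0$, and then both $w$ and $s_n$ would have simple zeros at $x_0$. This would give $\omega\sim C(x-x_0)^3$ with $C\ne0$, contradicting $\omega\ge0$.

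**(F4) Asymptotics and uniqueness** [HM]. We have $\sqrt{\lambda_n}=\pi n+o(1)$. The sequences $\lambda_n$ and $\int s(\cdot,\lambda_n)^2$ determine $Q$.

## 4. The spectral map is a symplectic shift

Define $z(Q)$ by
$$z_{2n-1}=\sqrt2\,\eta_n,\qquad z_{2n}=2\sqrt2\,\pi n\,\kappa_n .$$
In these coordinates $\nu$ is $\gamma$. Fix $\varepsilon=1/10$.

**Lemma 5.** *There is a Borel set $\Omega_0\subset W$ with $\mu(\Omega_0)=1$ and $\Omega_0+H=\Omega_0$, on which $z-g\in\ell^2$, $\eta_n=O(n^\varepsilon)$ and*
$$D(\lambda)=\prod_{n\ge1}\frac{\lambda_n-\lambda}{\pi^2n^2},\qquad\dot D(\lambda_n)=\frac{(-1)^n}{a_n}.\tag{4.1}$$
*The map $u=\mathbf 1_{\Omega_0}(z-g)$ satisfies the hypotheses of Proposition 4.*

*Proof.* **Step 1: almost sure asymptotics.** Compare [DJY] for this step. Take the potential $\xi$, write $\lambda=k^2$, and let $y$ be $c$ or $ks$. Then
$$y(x)=y^{(0)}(x)+\frac1k\int_0^x\sin k(x-t)\,y(t)\,\xi(dt),$$
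where $y^{(0)}$ is $\cos kx$ or $\sin kx$ and $\xi(dt)=\sigma\,dB_t$. Iteration gives the chaos expansion $y=\sum_jy^{(j)}$. The term $y^{(j)}(x)$ is a $j$-fold iterated integral whose kernel is bounded by $|k|^{-j}e^{|\operatorname{Im}k|}$. By hypercontractivity,
$$\Big\|\sum_{j\ge l}y^{(j)}(x)\Big\|_{L^p}\le C_{p,l}\,|k|^{-l}e^{|\operatorname{Im}k|}\qquad(|k|\ge1).\tag{4.2}$$

In the strip $|\operatorname{Im}k|\le3$, the same bound holds with $\sup_x$ inside the norm. To see this, expand $\sin k(x-t)$ and apply the Burkholder–Davis–Gundy inequality. The mean value inequality in $k$ and the Borel–Cantelli lemma, with $p$ large, then give almost surely
$$\sup_x|y-y^{(0)}|=O(|k|^{-1+\varepsilon}),\qquad\sup_x|y-y^{(0)}-y^{(1)}|=O(|k|^{-2+\varepsilon})\tag{4.3}$$
for $|\operatorname{Im}k|\le1$ and $\operatorname{Re}k\to\infty$. By Cauchy's estimate, $\partial_ky^{(1)}(1)=O(k^{-1+\varepsilon})$ for real $k$.

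Write $\sqrt{\lambda_n+m}=\pi n+\delta_n$. By (F4) and (4.3), $\delta_n=O(n^{-1+\varepsilon})$. Evaluate (4.3) at $x=1$ and $k=\pi n+\delta_n$, and replace $k$ by $\pi n$ in $y^{(1)}$. Taking $y=ks$ and $y=c$ gives, respectively,
$$\delta_n=\frac1{\pi n}\int_0^1\sin^2(\pi nt)\,\xi(dt)+O(n^{-2+2\varepsilon}),$$
$$e^{-\kappa_n}=1-\frac1{2\pi n}\int_0^1\sin(2\pi nt)\,\xi(dt)+O(n^{-2+2\varepsilon}).$$
Hence $z_j-g_j=O(j^{-1+2\varepsilon})$, which is square summable.

**Step 2: shifts.** Consider the property
$$\sup_x\big(|c(x,k^2)-\cos kx|+|ks(x,k^2)-\sin kx|\big)=O(k^{-1+\varepsilon})\quad\text{as }k\to+\infty.\tag{R}$$
If $Q$ satisfies (R), then so does $Q+h$, uniformly for $h'$ in bounded subsets of $L^2$. Indeed, the new solutions satisfy
$$\tilde y(x)=y(x)+\int_0^x\big[s(x)c(t)-c(x)s(t)\big]h'(t)\tilde y(t)\,dt,$$
and the kernel in brackets is $O(1/k)$. Taking $h'=-m$ in (4.3) shows that the bridge satisfies (R) almost surely.

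Let $\Omega_0$ be the set of $Q\in W$ that satisfy (R) and $z-g\in\ell^2$. It is Borel and has full measure.

Fix $Q\in\Omega_0$, and let $h$ range over a ball about $0$ in $H$. By (R), for all large $n$ the numbers $(\pi n\pm1)^2$ are not eigenvalues for any such $Q+h$. By continuity and (F4), $|\sqrt{\lambda_n}-\pi n|<1$ throughout the ball for large $n$. Now (R) gives, uniformly on the ball,
$$\sqrt{\lambda_n}=\pi n+O(n^{-1+\varepsilon}),$$
$$f_{2n-1}:=\sqrt2\,\psi_n^2=\sqrt2+e_{2n-1}+O(n^{-1+\varepsilon}),$$
$$f_{2n}:=2\sqrt2\,\pi n\,\chi_n=e_{2n}+O(n^{-1+\varepsilon}).$$

By (F2), the Jacobian matrix of $z$ is $M_{jl}=\int f_je_l$. So the $j$th row of $M-I$ has norm $O(j^{-1+\varepsilon})$ uniformly on the ball, and each row is continuous in $h$. These bounds are square summable. It follows that $\Omega_0+H=\Omega_0$ and that $u$ is $H$-$C^1$.

**Step 3: symplecticity and injectivity.** Since $f_l(0)=f_l(1)$, the $l$th column of $JM^\top$ is the coefficient sequence of the mean-zero function $f_l'\in L^2$. Thus (F2) gives
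$$(MJM^\top)_{jl}=\int f_jf_l'=J_{jl}.$$

By Hadamard's theorem, $D$ is a constant $C$ times the product in (4.1). That is,
$$\frac{kD(k^2)}{\sin k}=C\prod_n\Big(1+\frac{\eta_n}{\pi^2n^2-k^2}\Big).\tag{4.4}$$
Since $\eta_n=O(n^\varepsilon)$, this product tends to $1$ uniformly on the circles $|k|=\pi(N+\frac12)$. So (R) gives $C=1$, which proves (4.1).

By (F1), $\int s(\cdot,\lambda_n)^2=e^{\kappa_n}/a_n$. By (F4), $z$ is therefore injective on $\Omega_0$. The map $T=\mathrm{Id}+u$ sends $\Omega_0$ into itself and is the identity elsewhere, so it is injective. ∎

## 5. A renormalized trace formula

The next lemma is a renormalized form of the identity $\frac12\int q^2=\sum_nE_n$, both sides of which are infinite for white noise. No constant survives the renormalization, and this is why (1.2) needs no normalizing factor.

**Lemma 6.** *As $N\to\infty$, $\ \sum_{n\le N}E_n-\frac12|P_Ng|^2\to0$ in probability.*

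*Proof.* In this proof $D$ and $\Delta$ refer to the potential $\xi$. By (F1) and (4.1), the function
$$F(\lambda)=\frac{\Delta(\lambda)-\cos\sqrt{\lambda-m}}{D(\lambda)}$$
has residue $E_n/4$ at $\lambda_n+m$. Put $R=\pi(N+\frac12)$, and let $\Gamma$ be the circle $\lambda=k^2$, $k=Re^{i\vartheta}$, $0\le\vartheta\le\pi$. Almost surely, for large $N$,
$$\frac14\sum_{n\le N}E_n=\frac1{2\pi i}\oint_\Gamma F\,d\lambda .$$

On $\Gamma$ we have $|\sin k|\asymp e^{\operatorname{Im}k}$. By (4.4), with $\eta_n+m$ in place of $\eta_n$, the event that $|kD/\sin k|\ge\frac12$ on all of $\Gamma$ has probability tending to one. We work on this event.

For $0<t_1<\dots<t_j<1$, put
$$\Pi_j=\frac12\prod_\ell\frac{\sin k\ell}{k},\qquad \ell=t_2-t_1,\ \dots,\ t_j-t_{j-1},\ 1-t_j+t_1 .$$
Adding the Volterra series for $c(1)$ and $s'(1)$ shows that $\Pi_j$ is the $j$th kernel of $\Delta$. The function $\cos\sqrt{\lambda-m}$ is $\Delta$ for the constant potential $m$. So the numerator of $F$ is $\sum_{j\ge1}G_j$, where
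$$G_j=\int\Pi_j\,\xi(dt_1)\cdots\xi(dt_j)-m^j\int\Pi_j\,dt_1\cdots dt_j .$$
These terms obey the bound (4.2). Also $G_1=0$, because $\Pi_1$ does not depend on $t_1$.

For the denominator, (4.2) gives, in every $L^p$,
$$\frac{kD}{\sin k}=1+b+O(R^{-2}),\qquad b=\int_0^1\frac{\sin kt\,\sin k(1-t)}{k\sin k}\,\xi(dt)=O(R^{-1}).$$
Hence, in $L^1$ on our event and uniformly on $\Gamma$,
$$F=\frac k{\sin k}G_2+\frac k{\sin k}(G_3-bG_2)+O(R^{-3}).\tag{5.1}$$
The length of $\Gamma$ is $2\pi R^2$, so the error term is negligible.

The second term of (5.1) is $O(R^{-2})$ in $L^1$. We show that it is $o(R^{-2})$ for each fixed $\vartheta\in(0,\pi)$. Put $v=i/(2k)$. Then
$$2e^{ik}v^{-j}\,\Pi_j=\prod_\ell(1-e^{2ik\ell})\longrightarrow1$$
boundedly, and similarly $b/v\to m$ in every $L^p$. The iterated integrals of the constant $1$ of orders two and three are $(m^2-\sigma^2)/2$ and $(m^3-3\sigma^2m)/6$. Therefore, in every $L^p$,
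$$2e^{ik}v^{-2}G_2\to-\frac{\sigma^2}2,\qquad 2e^{ik}v^{-3}G_3\to-\frac{\sigma^2m}2 .$$
It follows that $e^{ik}v^{-3}(G_3-bG_2)\to0$. By dominated convergence in $\vartheta$, the second term of (5.1) is negligible too.

Finally, $G_2$ is entire in $\lambda$. At $k=\pi n$,
$$\Pi_2=\frac{(-1)^n}{4\pi^2n^2}\big(\cos2\pi n(t_2-t_1)-1\big),$$
so Itô's formula gives
$$G_2=\frac{(-1)^n}{16\pi^2n^2}\,(g_{2n-1}^2+g_{2n}^2).$$
The residue of $k/\sin k$ at $\lambda=\pi^2n^2$ is $2(-1)^n\pi^2n^2$. Thus the first term of (5.1) contributes exactly $\frac18|P_Ng|^2$. ∎

## 6. Proof of Theorem 1

**Convergence of the series.** We work under $\nu$. Almost surely $z_j=O(\sqrt{\log j})$. Put
$$\rho_n=\eta_n^2+4\pi^2n^2\kappa_n^2,\qquad S_n=\sum_{j\ne n}\frac{\eta_j}{\pi^2(j^2-n^2)}=O(n^{-1+\varepsilon}).$$
Using $\sum_{j\ne n}(j^2-n^2)^{-1}=3/(4n^2)$, we find
$$r_n:=\frac{a_n}{2\pi^2n^2}=\prod_{j\ne n}\Big|1+\frac{\eta_j-\eta_n}{\pi^2(j^2-n^2)}\Big|^{-1}=1-S_n+O(n^{-2+\varepsilon}).\tag{6.1}$$
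Taylor expansion gives $E_n=r_n\rho_n+O(n^{-2+\varepsilon})$. It therefore suffices to prove that $\sum_n\rho_nS_n$ converges.

We have $\mathbb E_\nu(\rho_nS_n)^2=O(n^{-2})$. For $n\ne l$, sign symmetry and partial fractions give
$$\mathbb E_\nu[\rho_nS_n\rho_lS_l]=C\sum_{j\ne n,l}\frac1{(j^2-n^2)(j^2-l^2)}=C\Big(\frac2{(n^2-l^2)^2}-\frac3{4n^2l^2}\Big).$$
So the series converges in $L^2$, and its tail after $N$ terms has second moment $O(1/N)$. It thus converges almost surely along $N=j^2$. Between consecutive squares there are $O(j)$ terms, each of size $O(j^{-2+3\varepsilon})$. Hence $U=\sum_n(E_n-\rho_n)$ converges $\nu$-almost surely.

**The density.** Apply Proposition 4 to the map of Lemma 5, for which $g\circ T=z$ on $\Omega_0$. Since $e^{-\Theta/\sigma^2}>0$, the law of $z$ is absolutely continuous with respect to $\gamma$. So $U(z)$ is defined $\mu$-almost surely.

We have $\frac12|P_Nz|^2=\sum_{n\le N}\rho_n$, so Lemma 6 gives $\Theta=-U(z)$. Proposition 4 now shows that the law of $z$ is
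$$\mathbf 1_{\mathcal S}\,e^{-U/\sigma^2}\,\gamma,\qquad\mathcal S=z(\Omega_0).$$
The set $\mathcal S$ is Borel, being an injective Borel image, and $\gamma(\mathcal S)>0$.

**The support.** Let $\mathcal O=\{\lambda_1<\lambda_2<\cdots\}$. Let $\mathcal S^*$ consist of the sequences that agree with some element of $\mathcal S$ in all but finitely many places. This set is analytic, hence $\gamma$-measurable, and it is invariant under finite changes. By Kolmogorov's zero–one law, $\gamma(\mathcal S^*)=1$.

We claim that $\mathcal S^*\cap\mathcal O=\mathcal S$. Suppose an element of $\mathcal O$ agrees with $z(Q)$ beyond the first $2N$ coordinates, where $Q\in\Omega_0$. Using (F3), move $\lambda_1,\dots,\lambda_N$ far to the left, in that order. Then move them to their target values in the reverse order, and adjust $\kappa_1,\dots,\kappa_N$. Each move adds an element of $H$ to $Q$, so we remain in $\Omega_0$. This proves the claim, and with it part (a).

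**Integrating out $\kappa$.** Fix the eigenvalues, and put $t_n=4a_n/\sigma^2$. Let $\gamma_n$ be the Gaussian density of $\kappa_n$ under $\nu$. The $n$th factor of (1.2) equals the $n$th factor of (1.3) times $p_{t_n}(\kappa_n)/\gamma_n(\kappa_n)$.

Since $K_0(t)=\sqrt{\pi/(2t)}\,e^{-t}(1+O(1/t))$, we have
$$\int\gamma_n\log\frac{\gamma_n}{p_{t_n}}=\tfrac12(r_n-1-\log r_n)+O(n^{-2}).$$
This is summable by (6.1). By Kakutani's theorem, $\prod_np_{t_n}/\gamma_n$ converges almost surely to a positive limit, which is the density of $\bigotimes p_{t_n}$ with respect to $\bigotimes\gamma_n$. Parts (b) and (c) follow, including the convergence of (1.3). ∎

## 7. Proof of Theorem 2

We use the following properties of the Birkhoff map, due to Kappeler and collaborators [KP, KMT]. They are collected in [KM, Theorem 1.1 and Sections 1–2].

1. $\Psi$ is a real analytic diffeomorphism of $\mathcal H$. It restricts to a real analytic diffeomorphism of the space $L^2_0$ of mean-zero $L^2$ functions.
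2. The coordinates $\zeta_j(q)=\langle\Psi(q),e_j\rangle$ satisfy $\int\nabla\zeta_j\,\partial_x\nabla\zeta_l=J_{jl}$, where $\nabla$ is the $L^2$ gradient.
3. $\|\Psi(q)\|_2=\|q\|_2$ for $q\in L^2_0$.

The argument is integration by parts along Hamiltonian vector fields, which is the classical KMS condition; see [AS].

Fix $l$, and put $X=\partial_x\nabla\zeta_l$. By property 1, $X$ is a continuous map from $\mathcal H$ to $L^2_0$. Property 2 says that $d\Psi(X)=e_l'$. Differentiating property 3 along $X$ gives
$$\langle q,X(q)\rangle=\langle\Psi(q),e_l'\rangle\qquad(q\in L^2_0).\tag{7.1}$$

Call a bounded open set $V\subset\mathcal H$ *small* if $d\Psi$ is bounded on $\Psi^{-1}(V)$. Then $X$ is bounded there too. By property 1, every point of $\mathcal H$ has a small neighbourhood. Let $f\in C_b^1(\mathcal H)$ be supported in a small set, and put $G=f\circ\Psi$.

On the span of $e_1,\dots,e_{2N}$, the vector field $P_NX$ is Hamiltonian and hence divergence free. Let $q_N=P_Nq$. Gaussian integration by parts and (7.1) give
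$$\mathbb E\big[dG(q_N)\,P_NX(q_N)\big]=\sigma^{-2}\,\mathbb E\big[G(q_N)\langle\Psi(q_N),e_l'\rangle\big].$$
Almost surely $q_N\to q$ in $\mathcal H$, and both integrands are bounded. We may therefore let $N\to\infty$.

Let $\tilde\mu$ be the law of $\Psi(q)$. Each basis vector $e=e_j$ is a multiple of some $e_l'$, so we obtain
$$\int\partial_ef\,d\tilde\mu=\sigma^{-2}\int f(p)\,\langle p,e\rangle\,\tilde\mu(dp).$$
Equivalently, the measure $\beta(dp)=\exp\big(\langle p,e\rangle^2/2\sigma^2\big)\,\tilde\mu(dp)$ satisfies $\int\partial_ef\,d\beta=0$ for all such $f$.

Fix $p\in\mathcal H$ and $t>0$. By compactness of the segment $[p,p+te]$, there is $r>0$ such that all the balls $B(p+se,2r)$ with $0\le s\le t$ are small. If $f\in C^1_b$ is supported in $B(p,r)$, then $\int f(\cdot-se)\,d\beta$ is constant for $s\in[0,t]$. Thus $\beta$ agrees with its translate near every point. By separability, the two measures are equal.

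So for each event $A$ depending only on the other coordinates, $C\mapsto\beta(\{\langle p,e\rangle\in C\}\cap A)$ is a multiple of Lebesgue measure. This says that under $\tilde\mu$ the coordinate $\langle p,e\rangle$ has law $\mathcal N(0,\sigma^2)$ and is independent of all the others. Since $e$ was an arbitrary basis vector, $\tilde\mu$ is the law of $q$. ∎

## 8. Proof of Theorem 3

**Step 1: the Dirac system.** Rescale time to $[0,1]$. Subtract the bridge part of $\mathcal B$ from $\varphi$, and absorb it in the phase of $d\mathcal W$. This represents $\mathrm{Sch}_\tau$ as an independent Gaussian translate of the sequence $(\lambda_n)$ defined by
$$dy=\tfrac i2\big(\lambda y\,dx+\bar y\circ dV\big),\qquad y(0)=1,\qquad\arg y(1,\lambda_n)=\pi n .\tag{8.1}$$
Here $V$ is a complex Brownian motion with $\mathbb E|V_1|^2=\tau$, the integral is in the Stratonovich sense, and the phase is $2\arg y$. Formula (1.4) is translation invariant, so it suffices to treat this sequence.

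Regard (8.1) as a real system for $(\operatorname{Re}y,\operatorname{Im}y)$, with fundamental matrix $Y(x,\lambda)$. Variation of constants about $\lambda=0$ shows that $Y$ extends to an entire function of $\lambda$ of exponential type.

We use the standard Wong–Zakai facts for linear equations. The matrices driven by the dyadic piecewise linear approximations of $V$ converge to $Y$ in probability, uniformly in $x$ and locally uniformly in $\lambda\in\mathbb C$. Their suprema over these sets have uniformly bounded moments of every order.

Put
$$D=Y_{21}(1,\cdot),\qquad\Delta=\tfrac12\operatorname{tr}Y(1,\cdot),\qquad\kappa_n=\log|y(1,\lambda_n)|,\qquad a_n=1/|\dot D(\lambda_n)|.$$
Since $\det Y=1$, we have $\Delta(\lambda_n)=(-1)^n\cosh\kappa_n$. The Lagrange identity gives $\dot D(\lambda_n)=\frac12(-1)^ne^{-\kappa_n}\int|y|^2$.

Replacing $dV$ by $e^{-2\pi ix}dV$ preserves its law and shifts $\lambda$ by $2\pi$. So, with $\eta_n=\lambda_n-2\pi n$, the sequence $(\eta_n,\kappa_n,a_n)$ is stationary. The phase at $x=1$ is increasing in $\lambda$ and has law $\mathcal N(\lambda,\tau/2)$, so $\lambda_0$ is Gaussian. Together with the moment bounds and the shift symmetry, this shows that $\eta_0$, $a_0$ and $\cosh\kappa_0$ have all moments.

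All sums and products over $\mathbb Z$ below are symmetric limits. By Cotlar's theorem [C], $\sum_{j\ne0}X_j/j$ converges almost surely for every stationary integrable sequence $(X_j)$. If $X_0\in L^2$, the same holds for $\sum_jX_j/(\lambda-\lambda_j)$ off the spectrum, because $\sum_{j\ne0}|X_j|(1+|\eta_j|)/j^2<\infty$.

**Step 2: reconstruction of $D$ and $\Delta$.** Write the system in the variables $(y_+,y_-)$, which equal $(y,\bar y)$ for real $\lambda$. At $\lambda=it$, the functions $\tilde y_\pm=e^{-(t/2+\tau/8)x}y_\pm$ satisfy the Itô equations
$$d\tilde y_+=-t\tilde y_+\,dx+\tfrac i2\tilde y_-\,dV,\qquad d\tilde y_-=-\tfrac i2\tilde y_+\,d\bar V .$$
By the Itô isometry, $(\tilde y_+,\tilde y_-)(1)\to(0,\tilde y_-(0))$ in $L^2$ as $t\to+\infty$. Hence, in probability,
$$\frac{D(it)}{\sin(it/2)}\to e^{\tau/8},\qquad\frac{\Delta(it)}{D(it)}\to-i.\tag{8.2}$$

By Cotlar's theorem, the product
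$$D_0(\lambda)=\frac{\lambda-\lambda_0}2\prod_{j\ne0}\frac{\lambda_j-\lambda}{2\pi j}=\sin\frac\lambda2\;\prod_j\Big(1+\frac{\eta_j}{2\pi j-\lambda}\Big)$$
converges. Recentering it at $n$ gives the convergence of (1.4), and shows that $t_n=4e^{-\tau/8}/(\tau|\dot D_0(\lambda_n)|)$. Moreover,
$$\log\Big|\frac{D_0(it)}{\sin(it/2)}\Big|=\sum_j\frac{2\pi j\,\eta_j}{4\pi^2j^2+t^2}+O\Big(\sum_j\frac{\eta_j^2}{j^2+t^2}\Big)\longrightarrow0,$$
by Abel summation and dominated convergence.

Hadamard's theorem gives $D=Ce^{b\lambda}D_0$ with $C$ and $b$ real. Both $|\dot D(\lambda_n)|$ and $|\dot D_0(\lambda_n)|$ are stationary sequences, so $b=0$. Then (8.2) gives $|C|=e^{\tau/8}$. Therefore
$$t_n=4a_n/\tau.\tag{8.3}$$

By the Lagrange identity, the two Weyl functions $Y_{11}/Y_{21}$ and $Y_{22}/Y_{21}$ at $x=1$ map the upper half-plane to the lower one. Their average is $\Delta/D$, and its Herglotz representation is
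$$\frac{\Delta(\lambda)}{D(\lambda)}=\sum_j\frac{a_j\cosh\kappa_j}{\lambda-\lambda_j}.$$
There is no linear term, by (8.2). There is no constant term either, by (8.2) and because the real part of the sum at $\lambda=it$ tends to $0$ by Abel summation. Comparing constant terms in the Laurent expansions at $\lambda_n$ gives
$$b_n:=\frac4\tau\frac{\dot\Delta(\lambda_n)}{\dot D(\lambda_n)}=\sum_{j\ne n}\frac{t_j\cosh\kappa_j+t_n\cosh\kappa_n}{\lambda_n-\lambda_j}.\tag{8.4}$$

**Step 3: integration by parts.** Suppose first that $v=V'\in L^2$. Take gradients with respect to $v$ in the inner product $\operatorname{Re}\int\bar fg$, and put $\{F,G\}=\operatorname{Im}\int\overline{\nabla F}\,\nabla G$. Variation of constants gives
$$\nabla\lambda_n=-\frac{y_n^2}{\int|y_n|^2},\qquad\nabla\kappa_n=-\tfrac12y_n\hat y_n .$$
Here $y_n=y(\cdot,\lambda_n)$, and $\hat y_n$ is the solution at $\lambda_n$ with $\operatorname{Im}(\bar y_n\hat y_n)=1$ and $\operatorname{Re}\int\bar y_n\hat y_n=0$. Thus $\{\lambda_n,\kappa_n\}=\frac12$.

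If $f_j$ and $f_n$ are any solutions at $\lambda_j\ne\lambda_n$, then
$$\operatorname{Im}\big(\overline{y_jf_j}\,y_nf_n\big)=\frac2{\lambda_n-\lambda_j}\Big(\operatorname{Im}(\bar y_jy_n)\operatorname{Im}(\bar f_jf_n)\Big)'.$$
Since $y_j$ and $y_n$ are real at both endpoints, all brackets between different indices vanish.

The rotation $v\mapsto e^{is}v$ conjugates $Y$ by the rotation of angle $s/2$. So at $s=0$ we have $\partial_s\Delta=0$ and $\partial_sD=\frac12(Y_{11}-Y_{22})$. It follows that
$$\partial_s\lambda_n=-a_n\sinh\kappa_n,\qquad\partial_s\kappa_n=-\dot\Delta(\lambda_n)/\dot D(\lambda_n).$$
The second formula comes from differentiating $\Delta(\lambda_n)=(-1)^n\cosh\kappa_n$ on the dense set $\{\kappa_n\ne0\}$, and extends by continuity.

Let $F$ be $\lambda_n$ or $\kappa_n$. Let $G$ be a $C^1_b$ function of finitely many pairs $(\lambda_j,\kappa_j)$, including $j=n$, with compact support in the variables $\lambda_j$. Let $P$ be the projection onto the step functions of a dyadic partition. On that space the field $iP\nabla F$ is divergence free. So for the piecewise linear approximation of $V$,
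$$\mathbb E\langle\nabla G,iP\nabla F\rangle=\frac2\tau\,\mathbb E\big[G\langle v,i\nabla F\rangle\big]=-\frac2\tau\,\mathbb E[G\,\partial_sF].$$
The first and last integrands are bounded by powers of $\sup\|Y\|$ over a compact set of $\lambda$. We may therefore refine the partition and pass to the limit. Using (8.3), we obtain
$$\mathbb E[\partial_{\kappa_n}G]=\mathbb E[G\,t_n\sinh\kappa_n],\qquad\mathbb E[\partial_{\lambda_n}G]=-\mathbb E[G\,b_n].\tag{8.5}$$

**Step 4: the conditional laws.** In the first identity of (8.5), take $G$ to be a function of $\kappa_n$ times a function of the other coordinates. This shows that, given all other coordinates, $\kappa_n$ has density $p_{t_n}$. As $t_n$ depends only on $\lambda$, the $\kappa_n$ are independent given $\lambda$.

Let $h(t)=-tK_0'(t)/K_0(t)$ be the mean of $t\cosh\kappa$ under $p_t$. The variable $t(\cosh\kappa-1)$ has density proportional to $w^{-1/2}(w+2t)^{-1/2}e^{-w}$, so it is stochastically dominated by a $\mathrm{Gamma}(\frac12)$ variable. Hence
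$$h(t)\le t+\tfrac12,\qquad\operatorname{Var}(t\cosh\kappa)\le1,\qquad|th'(t)|=|h(t)-\operatorname{Var}(t\cosh\kappa)|\le t+2 .$$
By the variance bound, the centered version of the series (8.4) converges in $L^2$ conditionally on $\lambda$. Therefore
$$\mathbb E[b_n\mid\lambda]=\sum_{j\ne n}\frac{h(t_j)+h(t_n)}{\lambda_n-\lambda_j}.\tag{8.6}$$

Now fix a typical configuration, and let its points with $|j|\le N$ vary over a compact subset of the simplex. For large $|j|$, the quantity $t_j$ changes by a factor $1+O(1/|j|)$. So the $j$th term of $\sum_jh(t_j)/(\lambda_n-\lambda_j)$ changes by $O((1+t_j)/j^2)$, which is summable. Thus (8.6) converges locally uniformly on the simplex.

By (1.4), the partial derivatives $\partial_{\lambda_n}\sum_{|j|\le R}\log K_0(t_j)$ then converge locally uniformly to (8.6). Hence the limit (1.5) exists and is a positive $C^1$ function $\Lambda$, with $\partial_{\lambda_n}\log\Lambda$ given by (8.6).

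Finally, use the second identity of (8.5), with $G$ a function of the interior points times a function of the exterior points. It shows that almost surely the conditional law $\varrho$ of the interior points satisfies $\partial_{\lambda_n}(\varrho/\Lambda)=0$ as a distribution, for every $|n|\le N$. The simplex is connected, so $\varrho$ is a constant multiple of $\Lambda\,d\lambda$. ∎
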